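\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\PR}{\mathsf P}
\newcommand{\EX}{\mathsf E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Asymptotic completeness and the Ising transfer matrix]{Particles and asymptotic completeness for the Ising transfer matrix in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
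We study the transfer matrix of the two dimensional Ising model in a non-zero magnetic field, at an arbitrary temperature.

We show that the entire energy-momentum spectrum is generated, by addition, from analytic particle bands. We construct two-particle wave operators and prove that they are complete outside the three-particle spectrum, in particular below three times the mass gap. In this region there is no singular continuous spectrum, and the scattering matrix is unitary.

The proofs use neither integrability nor a small parameter. They apply to every planar reflection positive nearest neighbor model with finitely many spin values and strong mixing, such as the Potts models above the critical temperature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In zero magnetic field, the transfer matrix of the planar Ising model is a second quantized operator: it acts on a Fock space, and its eigenvalues are products of one-particle eigenvalues \cite{Kau}. Hongler, Kyt\"ol\"a and Zahabi \cite{HKZ} identified the one-particle operator with a discrete analytic continuation, as a step towards a quantum field theoretic description of the model.

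A magnetic field destroys the fermionic algebra on which this rests. The Fock space is nevertheless expected to survive, in the form given to it by scattering theory. The model should have stable particles, and every state should be a superposition of states of such particles that move freely at large times. The second property is called asymptotic completeness. It is taken for granted in the physics of the Ising model in a field \cite{MW,Za,Rut}, and it is an old problem of mathematical quantum field theory.

In this paper we prove, for every temperature and every non-zero field, that the whole spectrum is that of a system of particles, and that asymptotic completeness holds whenever the energy and momentum do not allow three particles.

\subsection{Ising model}

The Ising model assigns spins $\pm1$ to the vertices of $\bZ^2$, with Boltzmann weight $\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v+h\sum_v\sigma_v)$. It costs nothing to work more generally. Let $S$ be a finite set of spin values, and consider the weight
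\[
\prod_{u\sim v}w(\sigma_u,\sigma_v)\prod_v a(\sigma_v),
\]
where $a$ and $w$ are strictly positive and the matrix $w$ is symmetric and positive semidefinite. We assume throughout the following strong mixing property.

\medskip
\noindent\textbf{(SM)} \emph{There are $n_0,C,c>0$ with the following property. Let $\Lambda$ be a square whose side is a multiple of $n_0$, and let $\Delta\subset\Lambda$. If two boundary conditions for $\Lambda$ differ only at a site $y$, then the two laws of the spins in $\Delta$ are at total variation distance at most $C|\Delta|e^{-c\,\mathrm{dist}(y,\Delta)}$.}
\medskip

This is known in the cases of interest.
\begin{itemize}
\item For the Ising model it holds for all $\beta>0$ and $h\neq0$, by Martinelli, Olivieri and Schonmann \cite{MOS} and Schonmann and Shlosman \cite{SS}.
\item For the $q$-state Potts model in zero field it holds for all $\beta<\beta_c$, by \cite{BD,Al,MOS}.
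\end{itemize}

\subsection{Transfer matrix and particles}

We introduce here the two points of view that the paper connects.

\subsubsection{Transfer matrix approach}

Under (SM) there is a unique Gibbs measure. Let $\sigma^{(t)}\in S^{\bZ}$ be its row $t$, and let $\nu$ be the law of a row. The infinite volume transfer matrix acts on $\cH=L^2(\nu)$ by
\[
(TF)(\sigma)=\EX\big[F(\sigma^{(1)})\,\big|\,\sigma^{(0)}=\sigma\big].
\]
It is self-adjoint, satisfies $0\le T\le1$, and commutes with the horizontal translations $\tau_x$. The Hamiltonian is $H=-\log T$, with $H=\infty$ on the kernel of $T$.

By an \emph{observable} we mean a function $F$ on $S^\bZ$ which, for some $c>0$, changes by $O(e^{-cr})$ when $\sigma$ is changed outside $[-r,r]$. For a momentum $p\in\bT=\bR/2\pi\bZ$, let $\cH(p)$ be the Hilbert space obtained from the observables and the form
\[
(F,G)_p=\sum_{x\in\bZ}e^{ipx}\Cov(\overline F,\tau_xG).
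\]
On this space $\tau_x$ acts as $e^{-ipx}$, and $T$ induces an operator $T(p)=e^{-H(p)}$. The orthogonal complement of the constants in $\cH$ is the direct integral of the spaces $\cH(p)$. We define the energy-momentum spectrum and its $n$-fold sums by
\[
\Sigma=\{(E,p)\in\bR\times\bT: E\in\spec H(p)\},\qquad \Sigma_n=\Sigma+\dots+\Sigma .
\]
The lowest energy in $\Sigma$ is the mass gap $m>0$.

\subsubsection{Scattering approach}

A particle, elementary or bound, is an eigenvector of some $H(p)$. Two independent excitations with total momentum $p$ are described by
\[
\cH_2(p)=\int_\bT^\oplus\cH(p-k)\otimes\cH(k)\,\frac{dk}{2\pi},\qquad
H_2(p)=\int_\bT^\oplus\big(H(p-k)\otimes1+1\otimes H(k)\big)\frac{dk}{2\pi}.
\]
Scattering theory compares $H(p)$ with $H_2(p)$.

Particle structure has mostly been established by expansions. Invariant subspaces of the transfer matrix with a given number of particles were constructed at high temperature by Minlos and Sinai and by Malyshev and Minlos \cite{MS,MM}; see also \cite{BrF}. Without a small parameter, Ornstein--Zernike asymptotics are known for the Ising model at $\beta<\beta_c$, $h=0$ \cite{CIV} and at $h\ne0$ \cite{Ott}. They describe the bottom of the spectrum seen by the spin. Given an isolated particle band, scattering states can be constructed for Euclidean lattice theories \cite{BF} and for quantum spin systems \cite{BDN}.

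Completeness is much less understood. For weakly coupled $P(\phi)_2$ it was proved in the two-particle region by Spencer and Zirilli \cite{SZ}, and in a three-particle region by Combescure and Dunlop \cite{CD}. On the lattice, Auil and Barata \cite{AB} treat the two-particle region under hypotheses on the Bethe--Salpeter kernel. Completeness is also known for models constructed from a factorizing scattering matrix \cite{Le}, and a weakened two-particle version holds in general relativistic theories \cite{DG}. We know of no earlier proof of two-particle completeness for a non-solvable lattice spin model outside a perturbative regime.

\subsection{Main results}

We first construct occupation numbers for the interacting model. We then use them to determine the structure of the spectrum and to prove completeness.

\subsubsection{Occupation numbers}

Let $\cA$ be the set of finitely supported maps $A:\bZ\to\{0,1,2,\dots\}$. We call them configurations, and we call $A(x)$ the label at $x$.

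\begin{prop*}[Proposition \ref{prop:number} in Section \ref{sub:number}]
There are observables $v_0=1,v_1,v_2,\dots$ such that, with $V_A=\prod_x\tau_xv_{A(x)}$, the map $\psi\mapsto(\langle V_A,\psi\rangle)_{A\in\cA}$ embeds $\cH$ isometrically in $\ell^2(\cA)$. If $\Pi_N$ projects on the configurations with at most $N$ occupied sites and all labels at most $N$, then
\[
\|(1-\Pi_N)T\|\le CN^{-1/2}.
\]
\end{prop*}

At bounded energy, the model is therefore uniformly approximated by a system of finitely many bodies with finitely many internal states. Multiplicative bases of this kind go back to \cite{MS,MM}, where they are controlled by cluster expansions. Here the bound comes from a reverse Poincar\'e inequality and a coupling.

\subsubsection{The spectrum at all energies}

\begin{thm*}[Theorem \ref{thm:spectrum} in Section \ref{sub:bands}]
We have $\Sigma_2\subset\Sigma$. The set $B=\Sigma\setminus\Sigma_2$ consists of isolated eigenvalues of finite multiplicity of the operators $H(p)$, and near each of its points it is a finite union of graphs of real analytic functions $E=\omega_a(p)$. Moreover
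\[
\Sigma=B\cup(B+B)\cup(B+B+B)\cup\cdots .
\]
\end{thm*}

We call the functions $\omega_a$ the \emph{bands}. As in the solvable case \cite{Kau,HKZ}, the spectrum of the transfer matrix is thus determined by its one-particle part.

\subsubsection{Asymptotic completeness}\label{sub:introac}

Fix $p$ and put $O_p=\{E:(E,p)\notin\Sigma_3\}$. This open set contains all energies below $3m$. In $O_p$ the spectrum of $H_2(p)$ is made of the branches
\[
k\mapsto\omega_a(p-k)+\omega_b(k).
\]
The derivative of a branch is the velocity of the second particle relative to the first. The critical values of the branches form the \emph{threshold set} $\Theta_p$, which is discrete in $O_p$.

Inside the spectral subspace of $H_2(p)$ for $O_p$, let $\cK_+$ and $\cK_-$ be the subspaces where the relative velocity is positive and negative, and let $P_\pm$ be the projections on them. They are the outgoing and incoming pairs. Symmetrization identifies each of them with the space of two bosons with distinct velocities.

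Given centered observables $F_1,\dots,F_d$ and square summable coefficients $\xi_{ij}(r)$, $r\ge1$, set
\begin{equation}\label{eq:X}
X\xi=\sum_{i,j,r}\xi_{ij}(r)\,F_i\cdot\tau_rF_j\in\cH(p),\qquad
X_0\xi=\sum_{i,j,r}\xi_{ij}(r)\,F_i\otimes\tau_rF_j\in\cH_2(p).
\end{equation}

\begin{thm*}[Theorems \ref{thm:wave} and \ref{thm:complete} in Sections \ref{sub:wave} and \ref{sub:complete}]
For every $p$ there is a unique pair of isometries $W_\pm:\cK_\pm\to\cH(p)$ that intertwine $H_2(p)$ with $H(p)$ and have the following property. For all $F_1,\dots,F_d$, all $f\in C_c^\infty(O_p\setminus\Theta_p)$, all $M$, and all $\xi$ supported in $r\ge R$,
\begin{equation}\label{eq:char}
\big\|f(H(p))X\xi-(W_+P_++W_-P_-)f(H_2(p))X_0\xi\big\|\le C_MR^{-M}\|\xi\|.
\end{equation}
The ranges of $W_+$ and $W_-$ are both equal to the continuous spectral subspace of $H(p)$ for $O_p$. The eigenvalues of $H(p)$ in $O_p\setminus\Theta_p$ have finite multiplicity and do not accumulate in this set.
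\end{thm*}

In words, every state outside the three-particle spectrum is the sum of a one-particle state and a two-particle scattering state. The scattering matrix $W_+^*W_-$ is unitary, and $H(p)$ has no singular continuous spectrum in $O_p$. The last step of the proof is the method of Enss \cite{En}. The passage from Euclidean to real time by polynomials in $T$ is an idea of Barata and Fredenhagen \cite{BF}.

\subsubsection{Limits of the results}

We do not prove completeness inside $\Sigma_3$, and our estimates are not uniform in the near-critical scaling limit. We also do not exclude that some bands are constant. A pair of particles with identically equal velocities does not scatter and is not part of $\cK_\pm$. For the Ising model in a field, the spaces $\cK_\pm$ are non-trivial for an open set of momenta (Section \ref{sub:complete}).

\section{Mixing and the Law of a Row}

Throughout, $C$ and $c$ are positive constants that may change from line to line. They depend on the model and on the finitely many observables and test functions under consideration.

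\subsection{Consequences of strong mixing}

\begin{lem}\label{lem:mixing}
\begin{enumerate}
\item[(a)] The Gibbs measure on $\bZ^2$ is unique. For each $\sigma\in S^\bZ$ there is a unique Gibbs measure $\PR_\sigma$ on the rows $t\ge1$ with boundary condition $\sigma$ in row $0$. Given $\sigma^{(0)}=\sigma$, the two half-planes are independent, with laws $\PR_\sigma$ and its mirror image. The operator $T$ maps observables to observables, and $0\le T\le e^{-c}$ on centered functions.
\item[(b)] For functions $f,f'$ on $S$, uniformly in $\sigma$,
\[
\big|\Cov_\sigma\big(f(\sigma^{(1)}_x),f'(\sigma^{(1)}_y)\big)\big|\le Ce^{-c|x-y|}\|f\|_\infty\|f'\|_\infty .
\]
\item[(c)] Fix observables $F_1,\dots,F_j$. The joint cumulant of $\tau_{x_1}F_1,\dots,\tau_{x_j}F_j$, each evaluated either on row $0$ or on row $t\ge0$, is at most $C(1+t)\exp(-c\max_{a,b}|x_a-x_b|)$ in absolute value.
\end{enumerate}
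\end{lem}

\begin{proof}
Consider a square of side $n\in n_0\mathbb N$ and two boundary conditions that agree within distance $r$ of $\Delta$. Changing the boundary spins one at a time, we see from (SM) that the two laws on $\Delta$ differ by at most $Cn|\Delta|e^{-cr}$. Any Gibbs measure restricted to the square is a mixture of such laws.

Large centered squares give uniqueness in the plane. Large squares resting on row $0$ give uniqueness in the half-plane, and hence the Markov property. A square of side of order $r$ resting on row $0$ shows that $\EX_\sigma F(\sigma^{(1)})$ changes by $O(e^{-cr})$ when $\sigma$ is changed outside $[-r,r]$. Such a square, centered at $x$ and avoiding $y$, gives (b).

Reflection symmetry and $w\ge0$, in the sense of matrices, give $T=T^*\ge0$. If $F$ is centered and depends on finitely many spins, a square of side of order $t$ gives $\langle F,T^tF\rangle\le C_Fe^{-ct}$ with $c$ independent of $F$. This proves (a).

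For (c), let $g$ be the largest gap between consecutive points $x_a$. It is at least $1/j$ times their diameter. Replace each $F_a$ by a function of the spins within distance $g/4$, at a cost $O(e^{-cg})$. Place the functions to the left of the gap in a square of side $O(1+t+g)$ whose boundary stays at distance of order $g$ from them and passes through the middle of the gap. All mixed moments of the left and right groups then factorize up to $C(1+t)e^{-cg}$. A cumulant is a polynomial in the moments, and it vanishes when they factorize exactly.
\end{proof}

By (c), the function $p\mapsto(F,T^tG)_p$ extends analytically to a strip around the real axis, independent of $t$, and is bounded there by $C(1+t)$. The inequalities $0\le T(p)\le e^{-c}$ hold for almost every $p$ by (a), and therefore for every $p$.

\subsection{The row measure}

For a finite set $I\subset\bZ$, let $\EX_I$ be the conditional expectation under $\nu$ given the spins outside $I$. Write $\sigma^{x\to s}$ for $\sigma$ with the spin at $x$ replaced by $s$, and put
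\[
\rho_{x,s}=\frac{w(s,\sigma^{(1)}_x)}{w(\sigma_x,\sigma^{(1)}_x)} .
\]

\begin{lem}\label{lem:row}
\begin{enumerate}
\item[(a)] The conditional probability $g(s\,|\,\sigma_{<0})$ of $\sigma_0=s$ given $(\sigma_x)_{x<0}$ has a version that is a strictly positive observable.
\item[(b)] For every interval $I$ and every $\psi\in\cH$,
\[
\|\psi-\EX_I\psi\|^2\le C|I|^C\sum_{y\in I}\|\psi-\EX_{\{y\}}\psi\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Averaging over the two half-planes, we find that the conditional odds of $\sigma^{x\to s}$ against $\sigma$ under $\nu$ are
\[
\frac{a(s)\,w(\sigma_{x-1},s)\,w(s,\sigma_{x+1})}{a(\sigma_x)\,w(\sigma_{x-1},\sigma_x)\,w(\sigma_x,\sigma_{x+1})}\,\big(\EX_\sigma\rho_{x,s}\big)^2 .
\]
By Lemma \ref{lem:mixing}(a), their logarithm is bounded and changes by $O(e^{-cr})$ when $\sigma$ is changed at distance $r$ or more from $x$.

Fix $o\in S$. These odds are continuous and $\nu$ has full support, so they are consistent. They define an energy $\mathcal E[x,y](\sigma)$, relative to the constant configuration $o$, for the configuration equal to $\sigma$ on $[x,y]$ and to $o$ elsewhere. Put $\Phi_{[x,x]}=\mathcal E[x,x]$ and, for $x<y$,
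\[
\Phi_{[x,y]}=\mathcal E[x,y]-\mathcal E[x+1,y]-\mathcal E[x,y-1]+\mathcal E[x+1,y-1].
\]
This is the change of a logarithm of odds at $x$ caused by a change at $y$, so $\|\Phi_{[x,y]}\|_\infty\le Ce^{-c(y-x)}$. By telescoping and continuity, $\nu$ is a Gibbs measure for the translation invariant interaction $\Phi$. For such interactions, (a) is a standard consequence of Ruelle's Perron--Frobenius theorem \cite[Chapter 5]{Ru}.

For (b), cut $I$ into halves $I_1,I_2$. The terms of $\Phi$ that cross the cut have bounded total norm. The conditional law on $I$ therefore has a density bounded above and below with respect to a product of measures on $I_1$ and $I_2$. The variance inequality for a product measure gives
\[
\|\psi-\EX_I\psi\|^2\le K\big(\|\psi-\EX_{I_1}\psi\|^2+\|\psi-\EX_{I_2}\psi\|^2\big)
\]
with $K$ independent of $I$. Iterate $\lceil\log_2|I|\rceil$ times.
\end{proof}

\subsection{A reverse Poincar\'e inequality}

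\begin{lem}\label{lem:reverse}
For $F\in\cH$ and $\psi=TF$ we have $\sum_y\|\psi-\EX_{\{y\}}\psi\|^2\le C\|F\|^2$.
\end{lem}

\begin{proof}
By density we may assume that $F$ is an observable. The measure $\PR_{\sigma^{y\to s}}$ is $\PR_\sigma$ reweighted by $\rho_{y,s}$, so
\[
\psi(\sigma^{y\to s})-\psi(\sigma)=\frac{\Cov_\sigma(F(\sigma^{(1)}),\rho_{y,s})}{\EX_\sigma\rho_{y,s}} .
\]
By Lemma \ref{lem:mixing}(b), the covariance matrix of the family $(\rho_{y,s})_{y,s}$ under $\PR_\sigma$ has bounded operator norm, uniformly in $\sigma$. Bessel's inequality gives
\[
\sum_{y,s}|\psi(\sigma^{y\to s})-\psi(\sigma)|^2\le C\,\EX_\sigma|F(\sigma^{(1)})|^2 .
\]
Integrate with respect to $\nu$.
\end{proof}

\section{Occupation Number Representation}

\subsection{Independent variables}

Choose $\delta>0$ with $g\ge2\delta$. Given the past $\sigma_{<x}$, partition $[0,1]$ into sets $D_s(\sigma_{<x})$, $s\in S$, as follows. Each $s$ first receives a fixed interval of length $\delta$. The rest of $[0,1]$ is cut, in a fixed order, into intervals of lengths $g(s\,|\,\sigma_{<x})-\delta$. If two pasts agree on their last $r$ sites, then the corresponding sets $D_s$ have a symmetric difference of measure $O(e^{-cr})$.

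Sample $\sigma$ from $\nu$. Given $\sigma$, sample variables $u_x$ independently and uniformly in $D_{\sigma_x}(\sigma_{<x})$. Given $\sigma_{<x}$ and $u_{<x}$, the variable $u_x$ is uniform in $[0,1]$. The $u_x$ are thus independent and uniform, and $\sigma$ solves the recursion
\begin{equation}\label{eq:rec}
\sigma_y=s\iff u_y\in D_s(\sigma_{<y}).
\end{equation}
The next lemma is the coupling of Bressaud, Fern\'andez and Galves \cite{BFG}, in a form that holds conditionally on the whole of $\sigma$.

\begin{lem}\label{lem:coupling}
Let $\sigma'_{\le x}$ be a random past which, given $\sigma$, is independent of $u_{>x}$. Extend it to $y>x$ by \eqref{eq:rec}. Then
\[
\PR\big[\sigma'_y\ne\sigma_y\text{ for some }y\ge x+r\,\big|\,\sigma,\sigma'_{\le x}\big]\le Ce^{-cr}.
\]
\end{lem}

\begin{proof}
Condition on $\sigma$, reveal the $u_y$ from left to right, and count $x$ as a disagreement. If the last disagreement occurred $j$ steps ago, the next site disagrees with probability at most $\min(1-\delta,Ce^{-cj})$.

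Let $J$ be the waiting time from one disagreement to the next. Uniformly in the history, $\PR[J=j]\le Ce^{-cj}$ and $\PR[J=\infty]\ge p_0>0$. For small $\varepsilon>0$ we therefore have $\EX[e^{\varepsilon J};J<\infty]\le1-p_0/2$. Summing a geometric series, we see that the distance from $x$ to the last disagreement has a bounded exponential moment.
\end{proof}

Take for $\sigma'_{\le x}$ a constant configuration and let $x\to-\infty$. It follows that $\sigma_y$ is almost surely a function of $u_{\le y}$. In particular $\cH$ is a subspace of $L^2(u)$.

\subsection{The number bound}\label{sub:number}

Let $\eta_0=1,\eta_1,\eta_2,\dots$ be the Haar basis of $L^2[0,1]$, ordered so that the first $2^\ell$ functions span the functions that are constant on dyadic intervals of length $2^{-\ell}$. The products $\eta_A=\prod_x\eta_{A(x)}(u_x)$, $A\in\cA$, form an orthonormal basis of $L^2(u)$.

Let $v_j(\sigma)$ be the average of $\eta_j$ over $D_{\sigma_0}(\sigma_{<0})$. It is an observable. The $u_x$ are independent given $\sigma$, so the orthogonal projection of $\eta_A$ on $\cH$ is
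\[
\EX[\eta_A\,|\,\sigma]=\prod_x\tau_xv_{A(x)}=V_A .
\]
Two properties will be used repeatedly:
\begin{equation}\label{eq:wick}
\EX V_A=0\ \text{ if }A\ne0,\qquad V_{A+A'}=V_AV_{A'}\ \text{ if the supports are disjoint.}
\end{equation}

\begin{prop}\label{prop:number}
The map $\psi\mapsto(\langle V_A,\psi\rangle)_A$ is an isometry from $\cH$ into $\ell^2(\cA)$. For all $\ell\ge0$ and $F\in\cH$,
\begin{equation}\label{eq:number}
\sum_A\#\{x:A(x)\ge2^\ell\}\,|\langle V_A,TF\rangle|^2\le C2^{-\ell}\|F\|^2 .
\end{equation}
Consequently $\|(1-\Pi_N)T\|\le CN^{-1/2}$.
\end{prop}

\begin{proof}
The first claim holds because $\langle V_A,\psi\rangle=\langle\eta_A,\psi\rangle$.

Let $\psi=TF$ with $F$ an observable. Fix $x$, resample $u_x$ uniformly in the dyadic interval of length $2^{-\ell}$ that contains it, and let $\sigma'$ be the resulting row. The pair $(\sigma,\sigma')$ is exchangeable, and
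\[
\sum_{A:\,A(x)\ge2^\ell}|\langle V_A,\psi\rangle|^2=\tfrac12\,\EX|\psi(\sigma)-\psi(\sigma')|^2 .
\]
The two rows agree to the left of $x$. They agree everywhere unless the dyadic interval contains one of the at most $2|S|$ cut points of the partition. Given $\sigma$, this has probability at most $C2^{-\ell}$, because $u_x$ is uniform in a set of measure at least $\delta$.

Let $G_r$ be the event that the last disagreement is at $x+r$. Lemma \ref{lem:coupling} gives $\PR[G_r\,|\,\sigma]\le C2^{-\ell}e^{-cr}$. On $G_r$ the function $\EX_{[x,x+r]}\psi$ takes the same value at $\sigma$ and at $\sigma'$. By exchangeability,
\[
\EX|\psi(\sigma)-\psi(\sigma')|^2\le C2^{-\ell}\sum_{r\ge0}e^{-cr}\,\|\psi-\EX_{[x,x+r]}\psi\|^2 .
\]
Summing over $x$ and applying Lemmas \ref{lem:row}(b) and \ref{lem:reverse}, we obtain \eqref{eq:number}. For the last claim, use \eqref{eq:number} once with $\ell=0$ and once with $2^\ell\le N<2^{\ell+1}$.
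\end{proof}

\subsection{Fixed momentum}

Let $\cA_0$ be the set of non-zero configurations whose leftmost occupied site is $0$. Every non-zero configuration is $\tau_xA$ for a unique $x\in\bZ$ and $A\in\cA_0$.

\begin{prop}\label{prop:fiber}
For every $p$, the map $F\mapsto((V_A,F)_p)_{A\in\cA_0}$ embeds $\cH(p)$ isometrically in $\ell^2(\cA_0)$, and the image of an observable depends continuously on $p$. Extend $T(p)$ by zero to $\ell^2(\cA_0)$. Then
\[
\|(1-\Pi_N)T(p)\|\le CN^{-1/2}\quad\text{for all }p,
\]
and $p\mapsto T(p)$ is continuous in operator norm.
\end{prop}

\begin{proof}
Let $F$ be a centered observable, and let $F^{[x]}=(\langle\tau_xV_A,F\rangle)_{A\in\cA_0}$ collect its coefficients with leftmost site $x$. These coefficients vanish for functions of $u_{<x}$ and for functions of $u_{>x}$. If $x>0$, then $F$ is within $O(e^{-cx})$ of a function of $\sigma_{<x}$, and so of $u_{<x}$. If $x<0$, then by Lemma \ref{lem:coupling} it is within $O(e^{-c|x|})$ in $L^2$ of a function of $u_{>x}$. Thus $\|F^{[x]}\|\le Ce^{-c|x|}$.

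The image of $F$ is $\sum_xe^{-ipx}F^{[x]}$, which is continuous in $p$. Parseval's identity in $\ell^2(\cA)$ shows that the scalar product of two images is $(F,G)_p$.

The bound on $(1-\Pi_N)T(p)$ holds for almost every $p$ by Proposition \ref{prop:number}. The matrix elements
\[
T(p)_{AA'}=\sum_ze^{ipz}\langle V_A,T\tau_zV_{A'}\rangle
\]
are continuous, so it holds for every $p$.

It remains to prove that $\Pi_NT(p)\Pi_N$ is norm continuous. Expand $\langle V_A,T\tau_zV_{A'}\rangle$ as a sum, over partitions of the factors $v_j$, of products of cumulants. By \eqref{eq:wick}, a block contained in one row contributes zero. So every block meets both rows, and one of them has diameter at least $|z|$, namely the block of the leftmost factor. Lemma \ref{lem:mixing}(c) gives
\[
\sup_A\sum_{A',z}(1+|z|)\,|\langle V_A,T\tau_zV_{A'}\rangle|<\infty ,
\]
where $A,A'$ run over the configurations retained by $\Pi_N$. The same holds with $A$ and $A'$ exchanged. By the Schur test, $\Pi_NT(p)\Pi_N$ is Lipschitz in $p$.
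\end{proof}

In particular $\Sigma$ is closed. The sets $\Sigma_n$ are closed as well, since $\bT$ is compact and energies are bounded below. Note also that the projection on $\cH(p)$ of the basis vector of $\ell^2(\cA_0)$ indexed by $A$ is $V_A$.

\section{The Energy-Momentum Spectrum}

\subsection{Products of distant observables}

For $n\ge2$, let $\cH_n(p)$ be the direct integral of $\cH(p_1)\otimes\dots\otimes\cH(p_n)$ over $p_1+\dots+p_n=p$. Let $T_n(p)$ act on it by $T(p_1)\otimes\dots\otimes T(p_n)$. For centered observables,
\begin{equation}\label{eq:free}
\Big(\bigotimes_lG_l,\;T_n(p)^t\bigotimes_lG_l'\Big)=\sum_ze^{ipz}\prod_l\langle G_l,T^t\tau_zG_l'\rangle .
\end{equation}
By norm continuity, the non-zero spectrum of $T_n(p)$ is $\{e^{-E}:(E,p)\in\Sigma_n\}$.

Fix centered observables $F_1,\dots,F_d$. Consider coefficients $\xi(x,i)$ indexed by positions $0=x_1<\dots<x_n$ and by $i\in\{1,\dots,d\}^n$. Extending \eqref{eq:X}, put
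\[
X\xi=\sum\xi(x,i)\prod_l\tau_{x_l}F_{i_l}\in\cH(p),\qquad X_0\xi=\sum\xi(x,i)\bigotimes_l\tau_{x_l}F_{i_l}\in\cH_n(p).
\]
We call $\xi$ \emph{$R$-separated} if $x_{l+1}-x_l\ge R$ for all $l$ on its support.

\begin{prop}\label{prop:gram}
Assume that $n=2$, or that the $F_i$ are of the form $V_A$, $A\in\cA_0$, and $R$ exceeds the diameters of these configurations. Then $X$ and $X_0$ are bounded on $R$-separated coefficients. For $R$-separated $\xi,\xi'$, for $f\in C^\infty[0,1]$ and for every $M$,
\[
\big|(X\xi,f(T(p))X\xi')-(X_0\xi,f(T_n(p))X_0\xi')\big|\le C_MR^{-M}\|\xi\|\|\xi'\| .
\]
If $f$ is only continuous, the same holds with $o(1)$, as $R\to\infty$, in place of $C_MR^{-M}$.
\end{prop}

\begin{proof}
First let $f(\lambda)=\lambda^t$. A matrix element of $X^*T(p)^tX$ is a sum over $z$ of $e^{ipz}$ times the covariance of a product on row $0$ with a product on row $t$ translated by $z$. In both cases of the statement, every non-empty proper subproduct of either product has mean zero. The covariance is therefore the sum, over the partitions of the $2n$ factors all of whose blocks meet both rows, of the products of the cumulants of the blocks.

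Each such term is at most $C(1+t)^n\prod e^{-c\,\mathrm{diam}}$, where the product is over the blocks and diameters are horizontal. This bound is summable over the positions in one row when those in the other row are fixed. The Schur test with $t=0$ gives the boundedness of $X$ and $X_0$.

The partition that pairs the $l$-th factors of the two rows, for each $l$, gives exactly \eqref{eq:free}. Every other partition has a block of diameter at least $R/2$. Indeed, if all diameters are less than $R/2$, then the blocks are pairs and respect the order. By the Schur test, the difference in the statement is at most
\[
C(1+t)^ne^{-cR}\|\xi\|\|\xi'\| .
\]
This proves the claim for polynomials, and by uniform approximation the claim for continuous $f$.

A smooth $f$ can be approximated within $C_Ms^{-M}$ by a polynomial of degree $s$. The coefficients of a polynomial of degree $s$ are at most $C^s$ times its supremum on $[0,1]$. Take $s=\lfloor\varepsilon R\rfloor$ with $\varepsilon$ small.
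\end{proof}

\begin{lem}\label{lem:add}
We have $\Sigma_2\subset\Sigma$, and hence $\Sigma_{n+1}\subset\Sigma_n$.
\end{lem}

\begin{proof}
Let $(E,p)\in\Sigma_2$, and let $f$ be smooth, supported near $e^{-E}$, with $f(e^{-E})\ne0$. Then $f(T_2(p))\neq0$. So $f(T_2(p))X_0\xi\ne0$ for some observables $F_i$ and some finitely supported $\xi$, where we allow all $r\in\bZ$. Shifting $\xi$ in $r$ multiplies $X_0\xi$ by a phase depending on $k$, and does not change the norm of $f(T_2(p))X_0\xi$. After a large shift, Proposition \ref{prop:gram} gives $f(T(p))\neq0$.
\end{proof}

\subsection{Counting clusters}

A \emph{gap} of a configuration is the distance between two consecutive occupied sites. Let $\Pi_{N,n,R}$ project on those $A\in\cA_0$ that are retained by $\Pi_N$ and have at least $n-1$ gaps of size $R$ or more. The next lemma plays the role of the HVZ theorem of $N$-body quantum mechanics \cite{RS}.

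\begin{lem}\label{lem:clusters}
Let $f\in C[0,1]$ with $f(0)=0$. Then $\|f(T(p))(1-\Pi_N)\|\to0$ as $N\to\infty$. If moreover $n\ge2$ and $f(e^{-E})=0$ whenever $(E,p)\in\Sigma_n$, then for every $N$
\[
\lim_{R\to\infty}\|f(T(p))\,\Pi_{N,n,R}\|=0 .
\]
\end{lem}

\begin{proof}
The first claim follows from Proposition \ref{prop:fiber} by approximating $f$ with polynomials without constant term.

We prove the second by downward induction on $n$. For $n>N$ the projection is zero. Assume the claim for $n+1$. By Lemma \ref{lem:add} it applies to $f$, so for $\varepsilon>0$ there is $R_1$ with $\|f(T(p))\Pi_{N,n+1,R_1}\|\le\varepsilon$.

Let $R\ge R_1$, and consider the configurations retained by $\Pi_{N,n,R}$ but not by $\Pi_{N,n+1,R_1}$. They have exactly $n-1$ gaps of size at least $R$, and all their other gaps are smaller than $R_1$. Each is thus, in a unique way, a sum of $n$ translates of configurations from a finite set that does not depend on $R$. By \eqref{eq:wick}, a vector supported on them projects to $X\xi\in\cH(p)$, where $\xi$ is $R$-separated and has the same norm.

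Since $f(T_n(p))=0$, Proposition \ref{prop:gram} applied to $|f|^2$ gives $\|f(T(p))X\xi\|=o(1)\|\xi\|$ as $R\to\infty$. The upper limit in the statement is therefore at most $\varepsilon$.
\end{proof}

\subsection{Analytic bands}\label{sub:bands}

In the next lemma, $L(k)$ denotes either $T(k)$, or $T(p-k)\otimes T(k)$ with $p$ fixed. A \emph{test vector} is an observable in the first case and a tensor product of two observables in the second.

\begin{lem}\label{lem:analytic}
Let $\lambda_0>0$ be an isolated eigenvalue of finite multiplicity of $L(k_0)$. For $k$ near $k_0$, let $Q(k)$ be the spectral projection of $L(k)$ for a small neighborhood of $\lambda_0$. Then $\Ran Q(k)$ has an orthonormal basis of eigenvectors
\[
e_\alpha(k)=Q(k)y_\alpha(k)
\]
with real analytic eigenvalues, where $y_\alpha(k)$ is a finite linear combination of fixed test vectors with real analytic coefficients. The scalar product of $e_\alpha(k)$ with any test vector is real analytic.
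\end{lem}

\begin{proof}
By norm continuity, for $k$ in an interval around $k_0$ the rank of $Q(k)$ is constant, and the spectrum near $\lambda_0$ stays at a positive distance from the rest. Choose an interval $J\ni\lambda_0$ that contains the former part, avoids the latter, and has its endpoints at a positive distance from both. Put
\[
q_s(\lambda)=\sum_{j/s\in J}\binom sj\lambda^j(1-\lambda)^{s-j}.
\]
By Hoeffding's inequality, $\|q_s(L(k))-Q(k)\|\le Ce^{-cs}$ for these $k$.

Let $y,y'$ be test vectors and $t\in\{0,1\}$. By Lemma \ref{lem:mixing}(c), the functions $\phi_s(k)=(y,L(k)^tq_s(L(k))y')$ extend analytically to a fixed strip, where they are bounded by $C^{s+1}$. On the real interval, $|\phi_{s+1}-\phi_s|\le Ce^{-cs}$. By the two-constants theorem, these differences decay geometrically in a complex neighborhood of each interior point of the interval. So $(y,L(k)^tQ(k)y')$ is real analytic.

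Choose test vectors $y_1,\dots,y_b$ whose projections form a basis of $\Ran Q(k_0)$. For $k$ near $k_0$ they still give a basis. Its Gram matrix $G_0(k)$ and the matrix $G_1(k)=((y_i,L(k)Q(k)y_j))_{i,j}$ are analytic. By Rellich's theorem \cite[Section II.6]{Ka}, the Hermitian matrix $G_0^{-1/2}G_1G_0^{-1/2}$ has analytic eigenvalues and analytic orthonormal eigenvectors. This gives all the claims.
\end{proof}

\begin{thm}\label{thm:spectrum}
We have $\Sigma_2\subset\Sigma$. Every point $(E,p)$ of $B=\Sigma\setminus\Sigma_2$ is an isolated eigenvalue of finite multiplicity of $H(p)$, and near it $\Sigma$ is a finite union of real analytic graphs. The set $\Sigma$ is the union over $n\ge1$ of the $n$-fold sums of $B$.
\end{thm}

\begin{proof}
The inclusion is Lemma \ref{lem:add}. Let $(E,p)\in B$, and let $f$ be continuous, equal to $1$ near $e^{-E}$, and of small support. The projection $\Pi_N-\Pi_{N,2,R}$ has finite rank. Lemma \ref{lem:clusters} with $n=2$ therefore shows that $f(T(p))$ is a norm limit of finite rank operators. So $E$ is an isolated eigenvalue of finite multiplicity, and Lemma \ref{lem:analytic} applies.

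A point of $\Sigma\setminus B$ is the sum of two points of $\Sigma$, each of energy smaller by at least $m$. The last claim follows by induction on the energy and from Lemma \ref{lem:add}.
\end{proof}

\section{Scattering Theory}

In this section $p$ is fixed, and we write $H$ and $H_2$ for $H(p)$ and $H_2(p)$. We write $H_2[k]$ for the fiber of $H_2$ at $k$. The sets $O_p,\Theta_p$ and the spaces $\cK_\pm$ were introduced in Section \ref{sub:introac}.

\subsection{Channels}

\begin{lem}\label{lem:channels}
The set $\Theta_p$ has no accumulation point in $O_p$. Every $E_0\in O_p\setminus\Theta_p$ lies in an open interval $I\subset O_p\setminus\Theta_p$ for which there are finitely many \emph{channels} $\alpha$ with the following properties.
\begin{enumerate}
\item[(a)] Each channel has an open arc $K_\alpha\subset\bT$ and a real analytic bijection $E_\alpha:K_\alpha\to I$ with $|E_\alpha'|$ bounded away from zero.
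\item[(b)] For each $k$, the spectral subspace of $H_2[k]$ for $I$ has an orthonormal basis of eigenvectors $e_\alpha(k)$ with eigenvalues $E_\alpha(k)$, indexed by the channels with $k\in K_\alpha$. The scalar products $(e_\alpha(k),F\otimes G)$ with observables are real analytic.
\item[(c)] There are observables $F_1,\dots,F_d$ and bounded real analytic functions $y_\alpha^{ij}$ such that
\[
e_\alpha(k)=\one_I(H_2[k])\sum_{i,j}y_\alpha^{ij}(k)\,F_i\otimes F_j,\qquad k\in K_\alpha .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar I\subset O_p$ be a compact interval and let $k_0\in\bT$. Suppose that $(E_1,p-k_0)$ and $(E_2,k_0)$ belong to $\Sigma$ and that $E_1+E_2\in\bar I$. Then neither point lies in $\Sigma_2$, since otherwise their sum would lie in $\Sigma_3$. By Theorem \ref{thm:spectrum}, the compact set of such pairs $(E_1,E_2)$ is discrete, hence finite, and the multiplicities are finite. So $H_2[k_0]$ has discrete spectrum in $O_p$.

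Fix $E_0\in O_p$. By Lemma \ref{lem:analytic} and norm continuity, near each $k_0$ the spectrum of $H_2[k]$ near $E_0$ is given by finitely many analytic branches, possibly none. They are sums of bands. Finitely many compact arcs of this kind cover $\bT$, and an analytic function has finitely many critical values on a compact arc. This proves the first claim.

If $E_0\notin\Theta_p$, only finitely many $k_0$ have $E_0\in\spec H_2[k_0]$, and all branches through these points have non-zero derivative. Apply Lemma \ref{lem:analytic} at each of them, on disjoint arcs. For a small enough interval $I$ around $E_0$, these branches account for all the spectrum in $I$, and each maps a subarc onto $I$. Finally, $\one_I(H_2[k])=\one_I(H_2[k])Q(k)$ on the arcs, which gives (c).
\end{proof}

The channels with $\pm E_\alpha'>0$ span the part of $\cK_\pm$ with energy in $I$. Since $\Theta_p$ is countable, $H_2$ is absolutely continuous on $\cK_\pm$, and these parts together span $\cK_\pm$.

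\subsection{Wave operators}\label{sub:wave}

\begin{thm}\label{thm:wave}
There is a unique pair of isometries $W_\pm:\cK_\pm\to\cH(p)$ that intertwine $H_2$ with $H$ and satisfy \eqref{eq:char}.
\end{thm}

\begin{proof}
We allow all $r\in\bZ$ in the definition of $X_0$. Let $\zeta_1,\dots,\zeta_s$ be square summable coefficients on $\bZ$, let $f_1,\dots,f_s\in C_c^\infty(\bR)$, and let $\varrho\ge0$. Proposition \ref{prop:gram} gives the comparison
\begin{multline}\label{eq:compare}
\bigg|\,\Big\|\sum_lf_l(H)X\one_{r>0}\zeta_l\Big\|-\Big\|\sum_lf_l(H_2)X_0\zeta_l\Big\|\,\bigg|\\
\le C_M\sum_l\Big((1+\varrho)^{-M}\|\zeta_l\|+\|\one_{r<\varrho}\zeta_l\|\Big).
\end{multline}
To see this, cut each $\zeta_l$ to $r\ge\varrho$ and expand the squares of the two norms.

\emph{Free propagation.} Fix $I$ as in Lemma \ref{lem:channels}, and include the observables of that lemma in the family $(F_i)$. For $\varphi=\sum_\alpha\varphi_\alpha(k)e_\alpha(k)$, define coefficients
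\[
(Y\varphi)_{ij}(r)=\sum_\alpha\int_{K_\alpha}e^{ikr}\varphi_\alpha(k)\,y_\alpha^{ij}(k)\,\frac{dk}{2\pi}.
\]
The map $Y$ is bounded. If $\chi\in C_c^\infty(I)$ equals $1$ on the energy support of $\varphi$, then Lemma \ref{lem:channels}(c) gives
\begin{equation}\label{eq:lift}
\chi(H_2)X_0Y\varphi=\varphi .
\end{equation}

We consider vectors of the form
\begin{equation}\label{eq:form}
\varphi_\alpha(k)=\sum_{i,j,r}b_\alpha^{ij}(k)\,e^{-ikr}\xi_{ij}(r),\qquad b_\alpha^{ij}\in C_c^\infty(K_\alpha),
\end{equation}
with $\xi$ finitely supported in $r\ge R\ge0$. The constants below depend on $b$, but not on $\xi$ or $R$. With $R=0$, this form covers all $\varphi$ with $\varphi_\alpha\in C_c^\infty(K_\alpha)$. By Lemma \ref{lem:channels}(b), it also covers $\varphi=f(H_2)X_0\xi$ for $f\in C_c^\infty(I)$, with $b$ independent of $\xi$.

Put $\varphi_t^\pm=e^{-itH_2}P_\pm\varphi$, and choose $c_0>0$ with $|E_\alpha'|\ge2c_0$ for all $\alpha$. The sequence $Y\varphi_t^\pm$ is the convolution of $\xi$ with a sum of kernels
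\[
\kappa_t(x)=\int e^{i(kx-tE_\alpha(k))}\,\tilde b(k)\,dk,\qquad\tilde b\in C_c^\infty(K_\alpha),\quad\pm E'_\alpha>0 .
\]
If $\pm t\ge0$ and $x\le c_0|t|$, the derivative of the phase is at least $2c_0|t|-x$ in absolute value. Integration by parts gives $|\kappa_t(x)|\le C_M(1+2c_0|t|-x)^{-M}$. With $\varrho(t)=R/2+c_0|t|$, we obtain
\begin{equation}\label{eq:prop}
\|\one_{r<\varrho(t)}Y\varphi_t^\pm\|\le C_M(1+R+|t|)^{-M}\|\xi\|\qquad\text{for }\pm t\ge0 .
\end{equation}
The same bound holds for $H_2\varphi_t^\pm$, which is of the same form.

\emph{Existence.} Put $\Psi^\pm(t)=\chi(H)X\one_{r>0}Y\varphi_t^\pm$. The derivative of $e^{itH}\Psi^\pm(t)$ has the same norm as
\[
H\chi(H)X\one_{r>0}Y\varphi_t^\pm-\chi(H)X\one_{r>0}YH_2\varphi_t^\pm .
\]
The corresponding free expression vanishes by \eqref{eq:lift}. By \eqref{eq:compare} and \eqref{eq:prop}, the derivative is $O((1+R+|t|)^{-M})\|\xi\|$ for $\pm t\ge0$. Hence the limit
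\[
W_\pm P_\pm\varphi=\lim_{t\to\pm\infty}e^{itH}\Psi^\pm(t)
\]
exists, and
\begin{equation}\label{eq:cook}
\|W_\pm P_\pm\varphi-\Psi^\pm(0)\|\le C_M(1+R)^{-M}\|\xi\|.
\end{equation}

Now take a finite sum of such vectors, each with its own choice of $I$, $Y$ and $\chi$. By \eqref{eq:compare}, \eqref{eq:lift} and \eqref{eq:prop}, the sum of the limits has the same norm as the sum of the vectors $P_\pm\varphi$. So $W_\pm$ does not depend on the choices and extends to an isometry on $\cK_\pm$. Shifting $t$ in the limit gives the intertwining property.

\emph{The relation \eqref{eq:char}.} By a partition of unity and density, we may assume that $f\in C_c^\infty(I)$ and that $\xi$ is finitely supported. Let $\varphi=f(H_2)X_0\xi$. The free expression corresponding to
\[
f(H)X\xi-\Psi^+(0)-\Psi^-(0)
\]
is $\varphi-P_+\varphi-P_-\varphi=0$. By \eqref{eq:compare} and \eqref{eq:prop} at $t=0$, this vector has norm $O(R^{-M})\|\xi\|$. Together with \eqref{eq:cook}, this proves \eqref{eq:char}.

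\emph{Uniqueness.} Let $W'_\pm$ be another such pair, and let $\varphi\in\cK_\pm$ have components in $C_c^\infty(K_\alpha)$. Apply \eqref{eq:char} with $f=\chi$ and coefficients $\one_{r\ge c_0|t|}Y\varphi_t^\pm$. As $t\to\pm\infty$ this gives $e^{-itH}W'_\pm\varphi=\Psi^\pm(t)+o(1)$, so $W_\pm'\varphi=W_\pm\varphi$.
\end{proof}

\subsection{Completeness}\label{sub:complete}

\begin{thm}\label{thm:complete}
The ranges of $W_+$ and $W_-$ are both equal to the continuous spectral subspace of $H$ for $O_p$. Every compact subset of $O_p\setminus\Theta_p$ contains only finitely many eigenvalues of $H$, counted with multiplicity.
\end{thm}

\begin{proof}
Fix $I$ as in Lemma \ref{lem:channels}, a compact interval $I'\subset I$, and a real $f\in C_c^\infty(I)$ equal to $1$ on $I'$. Let $\psi_j$ be unit vectors with spectral support in $I'$ that converge weakly to zero. We first show that they contain a definite proportion of distant pairs.

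By Lemma \ref{lem:clusters} with $n=3$, there are $N$ and $R_1$ such that
\[
\|(1-\Pi_N)f(H)\|\le\tfrac14,\qquad\|\Pi_{N,3,R_1}f(H)\|\le\tfrac14 .
\]
So the restriction of $\psi_j\in\ell^2(\cA_0)$ to the configurations retained by $\Pi_N-\Pi_{N,3,R_1}$ has norm at least $1/2$. These configurations have at most one gap of size $R_1$ or more. Apart from finitely many, each is uniquely of the form $A+\tau_rA'$, cut at that gap, with $A,A'$ in a fixed finite subset of $\cA_0$.

Since $\psi_j\to0$ weakly, there are $R_j\to\infty$ such that the restriction $\xi_j$ of $\psi_j$ to the configurations of this form with $r\ge R_j$ satisfies $1\ge\|\xi_j\|\ge1/2-o(1)$. Take for $(F_i)$ the corresponding observables $V_A$. By \eqref{eq:wick},
\[
\|\xi_j\|^2=(X\xi_j,\psi_j)=(f(H)X\xi_j,\psi_j).
\]
Put $\varphi_j=f(H_2)X_0\xi_j$. The relation \eqref{eq:char} gives
\begin{equation}\label{eq:lower}
\liminf_j\big|(P_+\varphi_j,W_+^*\psi_j)+(P_-\varphi_j,W_-^*\psi_j)\big|\ge\tfrac14 .
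\end{equation}

Eigenvectors of $H$ are orthogonal to $\Ran W_\pm$, because $H_2$ is absolutely continuous on $\cK_\pm$. An infinite orthonormal sequence of eigenvectors with eigenvalues in $I'$ would therefore contradict \eqref{eq:lower}. This proves the last claim.

The range of $W_+$ is a reducing subspace for $H$, contained in the continuous subspace for $O_p$. Suppose that it is a proper subspace. Continuous measures do not charge the countable set $\Theta_p$. So, for some $I$ and $I'$ as above, there is a unit vector $\psi\perp\Ran W_+$ in the continuous subspace, with spectral support in $I'$. By Wiener's theorem there are times $t_j\to+\infty$ such that $\psi_j=e^{-it_jH}\psi\to0$ weakly.

The first term in \eqref{eq:lower} is then zero. The second equals
\[
\big(e^{it_jH_2}P_-\varphi_j,\;W_-^*\psi\big).
\]
The estimate \eqref{eq:prop} extends to square summable $\xi$ by continuity. We use it with the sign $-$ and $t=-t_j$. It shows that the bounded sequence $Ye^{it_jH_2}P_-\varphi_j$ is supported in $r\ge c_0t_j$ up to an error that tends to zero, so it converges weakly to zero. By \eqref{eq:lift}, so does $e^{it_jH_2}P_-\varphi_j$. The second term thus tends to zero, which contradicts \eqref{eq:lower}.

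The proof for $W_-$ is the same, with $t_j\to-\infty$.
\end{proof}

The part of $H(p)$ in $O_p$ is therefore the direct sum of its point spectrum and a copy of $H_2(p)$ on $\cK_+$. For any observable $F$, the spectral measure of $t\mapsto(F,T^tF)_p$ below $3m$ consists of atoms and an absolutely continuous part, and the latter is the spectral measure of the two-particle form factor $W_+^*F$. These are the first two terms of the form factor expansion.

\begin{rem*}
For the Ising model with $h\ne0$, the two-particle continuum is not empty. If $F$ is real and depends on the spins in a finite set $\Delta$, then $C\sum_{x\in\Delta}\sigma_x\pm F$ are increasing for large $C$. By the FKG inequality, $m$ is therefore the decay rate of the truncated two-point function of the spin along an axis. By Ott's theorem \cite{Ott}, this function is asymptotic to a multiple of $t^{-1/2}e^{-mt}$.

If all the bands that reach the energy $m$ were constant, then $m$ would be an isolated atom of the spectral measure of the spin, and there would be no factor $t^{-1/2}$. So some non-constant band has minimum $m$. Near that minimum it takes distinct velocities, and $\cK_\pm\ne0$ for an open set of total momenta, at energies close to $2m$.
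\end{rem*}

\end{document}
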